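\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathbb I}
\newcommand{\Orb}{\mathbb O}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ar}{\mathrm{Ar}}
\newcommand{\ABV}{\mathrm{ABV}}
\newcommand{\sig}{\operatorname{sig}}
\newcommand{\rank}{\operatorname{rank}}
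\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\bD}{\boldsymbol\Delta}
\newcommand{\bp}{\mathbf p}
\newcommand{\br}{\mathbf r}

\title{Multiplicity one in Arthur packets for real classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Adams, Arancibia Robert and Mezo have shown that Arthur's packets for a real
symplectic or special orthogonal group agree with the microlocal packets of
Adams, Barbasch and Vogan. Their theorem equates two virtual characters without
determining the coefficients. We prove that every nonzero coefficient is $\pm1$.
For all Arthur parameters of $\Sp_{2n}(\R)$ and $\SO(p,q)$, both kinds of packet
are multiplicity free. No hypothesis is made on the infinitesimal character.
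\end{abstract}

\tableofcontents

\section{Introduction}

Arthur's conjectures attach to each A-parameter
\[
\psi_G:W_\R\times\mathrm{SL}_2\to{}^\vee G^\Gamma
\]
a finite packet of irreducible representations of $G(\R)$. To each member of the
packet they attach a finite-dimensional representation of the component group
$A_{\psi_G}$ of the centralizer of $\psi_G$. In this paper $G(\R)$ is
$\Sp_{2n}(\R)$ or $\SO(p,q)$. These are the pure real forms of the symplectic
and special orthogonal groups, and their packets have two constructions.

The first is due to Arthur \cite{Ar} for quasisplit forms, and to M\oe glin and
Renard \cite{MR1,MR2,MR3} for the others. Let $w$ be conjugation by an element
of $\mathrm O(p,q)-\SO(p,q)$ if $G$ is an even orthogonal group, and the
identity otherwise. The packet $\widetilde\Pi^\Ar_{\psi_G}$ consists of orbits
$\tilde\pi=\{\pi,w\pi\}$, and its stable character is
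\begin{equation}\label{etaAr}
\eta^\Ar_{\psi_G}=\sum_{\tilde\pi\in\widetilde\Pi^\Ar_{\psi_G}}
\mathrm{Tr}\bigl(\tau^\Ar_{\psi_G}(\tilde\pi)(s_{\psi_G})\bigr)\,\tilde\pi,
\qquad s_{\psi_G}=\psi_G(1,-1).
\end{equation}
The second construction \cite{ABV} is microlocal. It yields
\begin{equation}\label{etaABV}
\eta^\ABV_{\psi_G}=\sum_{\pi\in\Pi^\ABV_{\psi_G}}
(-1)^{d(\pi)-d(S_{\psi_G})}\dim\bigl(\tau^\ABV_{\psi_G}(\pi)\bigr)\,\pi .
\end{equation}
Here $d(\pi)$ and $d(S_{\psi_G})$ are the dimensions of the orbits of geometric
parameters attached to $\pi$ and $\psi_G$. The dimension of
$\tau^\ABV_{\psi_G}(\pi)$ is the multiplicity of the conormal bundle of
$S_{\psi_G}$ in the characteristic cycle of the perverse sheaf of $\pi$.

The main theorem of \cite{AAM} (Theorem 9.3 there), extended to all pure real
forms in \cite{AM}, states that
\begin{equation}\label{AAMthm}
\eta^\Ar_{\psi_G}\text{ is the image of }\eta^\ABV_{\psi_G}\text{ under }
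\pi\mapsto\tilde\pi .
\end{equation}
It does not say what the common coefficients are. The following problem is left
open in the introduction of \cite{AAM}, and is a stated goal of \cite{MR1}.

\begin{description}
\item[Multiplicity one] Prove that the representations $\tau_{\psi_G}(\pi)$ of
the abelian group $A_{\psi_G}$ are irreducible, \emph{i.e.} one-dimensional.
\end{description}

The analogous statement is known for $p$-adic classical groups \cite{M1}, for
complex classical groups \cite{MR5}, and for real unitary groups \cite{MR4}. For
our groups it is known when $\psi_G$ is tempered, of Adams--Johnson type
\cite{AMR}, or unipotent \cite{M2,MR3}. It is also known when the non-unipotent
part of $\psi_G$ is sufficiently regular \cite{MR1}, and when $\pi$ is a scalar
highest weight module \cite{MR6}. Recently Adams, Ionov, Mason-Brown and Vogan
\cite{AIMV} expressed the microlocal packets of any real group as induced from
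unipotent packets, and deduced their unitarity. As in \cite{MR1}, the induced
representations in their formula may be reducible. Our main result solves the
problem for every parameter.

\begin{thm}\label{main}
Let $G(\R)$ be $\Sp_{2n}(\R)$ or $\SO(p,q)$, and let $\psi_G$ be any
A-parameter for $G$.
\begin{enumerate}
\item[(a)] $\tau^\Ar_{\psi_G}(\tilde\pi)$ is one-dimensional for every
$\tilde\pi\in\widetilde\Pi^\Ar_{\psi_G}$.
\item[(b)] $\tau^\ABV_{\psi_G}(\pi)$ is one-dimensional for every
$\pi\in\Pi^\ABV_{\psi_G}$, and $\pi\mapsto\tilde\pi$ is a bijection
$\Pi^\ABV_{\psi_G}\to\widetilde\Pi^\Ar_{\psi_G}$. In particular, if $G$ is not
an even orthogonal group then
\[
\eta^\Ar_{\psi_G}=\eta^\ABV_{\psi_G}
=\sum_{\pi\in\Pi^\ABV_{\psi_G}}(-1)^{d(\pi)-d(S_{\psi_G})}\,\pi .
\]
\item[(c)] If $G$ is an even orthogonal group then
$\Pi^\ABV_{\psi_G}\cap\Pi^\ABV_{w\psi_G}$ is exactly the set of $w$-fixed
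members of $\Pi^\ABV_{\psi_G}$.
\end{enumerate}
\end{thm}

Part (c) describes the overlap of the two packets in the union of
\cite[Theorem 9.3(b)]{AAM}, which is shown there to be empty at regular
infinitesimal character.

Let us outline the proof. M\oe glin and Renard reduce the description of packets
to parameters of good parity. The packet of such a parameter is a sum of
representations cohomologically induced from subgroups
\[
\mathrm U(p_1,q_1)\times\cdots\times\mathrm U(p_m,q_m)\times G'(\R).
\]
On each unitary factor one takes a character, encoded by a segment $[B_i,A_i]$.
On $G'(\R)$ one takes a member of a unipotent packet, attached to a partition
$(2r_1+1,\dots,2r_d+1)$. The induction is only in the weakly fair range, and it
does not preserve irreducibility (see the example ending Section
\ref{commsec}). We must show that the induced representations are multiplicity
free and pairwise disjoint.

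We remove the summands of $\psi_G$ one at a time, always choosing a summand that
carries the largest coordinate of the infinitesimal character. There are three
cases.
\begin{enumerate}
\item The summand is unipotent. We show that the packet consists of theta lifts
from a smaller group, and apply Howe duality.
\item The summand is a segment and the group is symplectic. We move this segment
to the last stage of the induction. That stage then preserves irreducibility and
is injective.
\item The summand is a segment $[B,A]$ and the group is orthogonal.
Irreducibility now fails. We lift the packet to a symplectic group, adding a
unipotent summand of dimension exactly $2A+1$. The lift is large enough to
detect all multiplicities, and small enough to fall under case 2.
\end{enumerate}

Section \ref{prelim} fixes notation and states the results we quote. It also
formulates Theorem \ref{mfree}, from which Theorem \ref{main} follows, and which
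includes metaplectic groups. Section \ref{sympsec} treats case 2 and proves that
the full theta lifts needed in case 3 are irreducible. Section \ref{commsec}
proves that theta lifting commutes with cohomological induction in the range we
need. Theorem \ref{mfree} is proved in Section \ref{proofsec}, and Theorem
\ref{main} in Section \ref{compsec}.

Several ideas come from earlier work. Removing the largest summand by a theta
lift is M\oe glin's method for unipotent packets \cite{M2}. Deducing
irreducibility from the surjectivity of an enveloping algebra onto a ring of
differential operators goes back to Bernstein and Vogan \cite{V2}. The exchange
of nested segments in Lemma \ref{exchange} is a statement about
$\mathrm U(p,q)$ that can also be approached through Trapa's tableaux
\cite{Tr}. Proposition \ref{commute} is a cohomological analogue of Kudla's
induction principle \cite{Ku}. Its precursors are the theta lifts of
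$A_\fq(\lambda)$ modules computed in \cite{Li,Co}.

We do not treat the non-pure forms $\Sp(p,q)$ and $\SO^*(2n)$, for which
$A_{\psi_G}$ must be replaced by a possibly non-abelian cover. Nor do we
determine which of the induced representations vanish.

\section{Cohomological induction and theta lifting}\label{prelim}

This section sets up the two operations from which packets are built, and then
recalls the results of M\oe glin and Renard in terms of them.

\subsection{Spaces and modules}

A \emph{space} is a finite-dimensional complex vector space $V=V^+\oplus V^-$
with a non-degenerate bilinear form. Either the form is symmetric and
$V^+\perp V^-$, in which case $\epsilon_V=1$, or it is alternating and $V^\pm$
are Lagrangian, in which case $\epsilon_V=-1$. Let $\g_V=\fk_V\oplus\fp_V$ be
the Lie algebra of the full isometry group, and let $K_V$ be the stabilizer of
the decomposition. Thus $(\g_V,K_V)$ is the Harish-Chandra pair of a real
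orthogonal or symplectic group. For orthogonal $V$ put
$\sig V=\dim V^+-\dim V^-$. The characters of the real orthogonal group that are
trivial on its identity component are generated by $\det$ and
$\varsigma=\det_{V^+}$.

Fix a coset $\I$, equal to $\Z$ or $\frac12+\Z$. If $\I=\Z$, all orthogonal
spaces have even dimension. If $\I=\frac12+\Z$, they have odd dimension. In the
latter case, for symplectic $V$, we replace $K_V$ by its metaplectic cover and
consider only genuine modules.

A \emph{$V$-module} is a $(\g_V,K_V)$-module of finite length. It is
\emph{multiplicity free} if its composition factors are pairwise non-isomorphic.
Infinitesimal characters are written as lists of coordinates, up to order and
signs. One is \emph{bounded by $A$} if its coordinates lie in the real interval
from $-A$ to $A$.

\subsection{Cohomological induction}\label{cohind}

Let a pair $(\g,K)$ act on a smooth variety $X$, with $\g$ spanning every
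tangent space. An \emph{equivariant sheaf} is a quasi-coherent $\cO_X$-module
with compatible actions of $\g$ and $K$, where $\g$ obeys the Leibniz rule. We
use Kashiwara's theorem in the following form.

\begin{description}
\item[(K)] Let $\cM$ be an equivariant sheaf supported on a closed orbit
$K\cdot x$ of codimension $c$. Then $\mathrm{Tor}^{\cO_X}_j(\C_x,\cM)=0$ for
$j\ne c$. The functor $\cM\mapsto\mathrm{Tor}^{\cO_X}_c(\C_x,\cM)$, called the
\emph{fibre}, is an equivalence from such sheaves to $(\g_x,K_x)$-modules.
\end{description}

A \emph{segment} is a set $\Delta=[B,A]=\{B,B+1,\dots,A\}\subset\I$. We write
$a=A-B+1$ and $t=A+B$. Let $X_V$ be the variety of isotropic $a$-planes in $V$.
Such a plane has \emph{type $(p,q)$} if $W=W^+\oplus W^-$ with
$W^\pm\subset V^\pm$ of dimensions $p$ and $q$. The planes of type $(p,q)$, if
there are any, form a closed $K_V$-orbit. Choose one and write
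$V=W\oplus V'\oplus W^*$, compatibly with $V^\pm$. The stabilizer of $W$ is
\[
\fq=\gl(W)\oplus\g_{V'}\oplus\fu .
\]
Put $K_W=\GL(W^+)\times\GL(W^-)$, and let $K_L\subset K_V$ be the subgroup that
preserves $W$ and $W^*$. The group $\GL(W)$ acts on $\bigwedge^{\rm top}\fu$ by
$\det^{2\rho_V}$, where
\[
\rho_V=\tfrac12(\dim V-a-\epsilon_V).
\]
Put $\chi_\Delta=\det_W^{\rho_V-t/2}$. For a $V'$-module $\pi'$, let
$\cM_{p,q}(\Delta,\pi')$ be the equivariant sheaf supported on the orbit of $W$
with fibre $\chi_\Delta\otimes\pi'$. Define
\[
\cR^i_{p,q}(\Delta,\pi')=H^i\bigl(X_V,\cM_{p,q}(\Delta,\pi')\bigr).
\]
This is cohomological induction. Indeed, put $S=\dim(\fu\cap\fk_V)$ and let
$P_j$ be the derived Bernstein functors from $K_L$ to $K_V$. By \cite{HMSW,Os},
\begin{equation}\label{bernstein}
\cR^i_{p,q}(\Delta,\pi')\cong P_{S-i}\bigl(\cU(\g_V)\otimes_\fq Z\bigr),
\qquad Z=\chi_\Delta\otimes\pi'\otimes\textstyle\bigwedge^{\rm top}\fu^* .
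\end{equation}
The functors $\cR^i_{p,q}$ append $\Delta$ to the infinitesimal character. They
commute with twisting by $\det$ and $\varsigma$.

An \emph{ordered sequence} is a sequence of segments
$\bD=(\Delta_1,\dots,\Delta_m)$ with $t_1\ge\cdots\ge t_m>0$. Given types
$\bp=((p_i,q_i))_i$, put
\[
\cR_\bp(\pi)=\cR^0_{p_1,q_1}\bigl(\Delta_1,\cdots
\cR^0_{p_m,q_m}(\Delta_m,\pi)\cdots\bigr).
\]
A simple module with real infinitesimal character $\lambda$ is \emph{weakly
unipotent} if no infinitesimal character of norm less than $|\lambda|$ occurs in
its tensor product with a finite-dimensional module of the Lie algebra.

\begin{lem}[{\cite{V1}, \cite[Chapter XII]{KV}}]\label{fair}
Let $\bD$ be ordered, and let $\pi$ have weakly unipotent composition factors.
Then at each stage in the definition of $\cR_\bp(\pi)$ the functors $\cR^i$ with
$i>0$ vanish. Hence $\cR_\bp$ is exact on such modules. If $\pi$ is also
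unitary, then so is $\cR_\bp(\pi)$.
\end{lem}

This is the vanishing and unitarity theorem in the weakly fair range, applied to
each tail of $\bD$ and combined with induction in stages. For orthogonal groups
one applies it to the special orthogonal subgroup.

\subsection{Theta lifting}

Let $V$ and $U$ be spaces with $\epsilon_U=-\epsilon_V$. Define $r=r(V,U)$ by
\begin{equation}\label{rdef}
\dim U=\dim V+2r+1-\epsilon_V .
\end{equation}
We only consider pairs with $r\ge0$. View $V\otimes U$ as the space of linear
functions on $\Hom(V,U)$. The annihilator $\mathbb L$ of
$\Hom(V^+,U^+)\oplus\Hom(V^-,U^-)$ is Lagrangian. The Fock model $\omega_{V,U}$
is the module over the Weyl algebra of $V\otimes U$ generated by a vacuum vector
killed by $\mathbb L$. We let the orthogonal one of $K_V$, $K_U$ fix the vacuum.
Put
\[
\Theta_j(\pi)=H_j(\g_V,K_V;\omega_{V,U}\otimes\pi),\qquad\Theta=\Theta_0 .
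\]
The functor $\Theta$ is right exact. For simple $\pi$ it gives the full theta
lift of the contragredient of $\pi$. We use the following facts about simple
modules.

\begin{description}
\item[(T1)] If $\Theta(\pi)\ne0$, its maximal semisimple quotient $\theta(\pi)$
is simple and determines $\pi$ \cite{Ho}.
\item[(T2)] The conservation relations \cite[Section 7]{SZ}, together with
$r\ge0$, give three statements.
(a) If $V$ is orthogonal, at least one of $\Theta(\pi)$ and
$\Theta(\pi\otimes\det)$ is nonzero.
(b) If $U$ is orthogonal, $\sigma$ and $\sigma\otimes\det$ are not both theta
lifts from $V$.
(c) If $V_1\not\cong V_2$ are orthogonal of the same dimension and
$\sig V_1\equiv\sig V_2\pmod4$, then no $U$-module is a theta lift from both.
\item[(T3)] In the stable range $\Theta(\pi)\ne0$ \cite{PP}. If in addition $V$
is orthogonal and $\pi$ is unitary, then $\Theta(\pi)$ is simple
\cite[Theorem A]{LM}.
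\end{description}

\begin{lem}\label{AV}
Let $\pi$ be simple with infinitesimal character $\lambda$. Then $\Theta_j(\pi)$
has finite length and infinitesimal character $(\lambda,r,r-1,\dots)$. Its
associated variety lies in the closure of
\[
\{\phi\phi^*:\phi\in\Hom(V,U),\ \phi^*\phi\in\mathrm{AV}(\pi)\}.
\]
\end{lem}

\begin{proof}
The invariants in $\cU(\g_U)$ act on $\omega_{V,U}$ through those in
$\cU(\g_V)$ \cite{Pr}. Wigner's lemma then gives the infinitesimal character.

Filter $\omega_{V,U}$ by degree and give $\pi$ a good filtration. The complex
$(\bigwedge\fp_V\otimes\omega_{V,U}\otimes\pi)_{K_V}$ inherits a filtration,
whose associated graded complex has homology
\[
\mathrm{Tor}_j^{S(\fp_V)}(\mathrm{gr}\,\omega_{V,U},\mathrm{gr}\,\pi)_{K_V}.
\]
Now $\mathrm{gr}\,\omega_{V,U}$ is the ring of functions on
$\Hom(V^+,U^+)\oplus\Hom(V^-,U^-)$. The Tor module is finite over this ring, and
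is supported where $\phi^*\phi\in\mathrm{AV}(\pi)$. By classical invariant
theory the $K_V$-invariant functions are generated by the entries of
$\phi\phi^*\in\fp_U$. Hence $\mathrm{gr}\,\Theta_j(\pi)$ is finite over
$S(\fp_U)$, with the stated support. A finitely generated module with an
infinitesimal character has finite length.
\end{proof}

\subsection{Unipotent modules and Howe families}

Let $\br=(r_1\ge\cdots\ge r_d\ge0)$ with $r_i\in\I$. Let $V_0,\dots,V_d$ be
spaces of alternating type with $r(V_i,V_{i-1})=r_i$. We require
$\dim V_d\le1$, and that $V_d$ be orthogonal if $\I=\Z$. Let $\lambda_\br$ be
the infinitesimal character built by appending the strings $(r_i,r_i-1,\dots)$
as in Lemma \ref{AV}. It is the one attached to the dual nilpotent orbit with
partition $(2r_i+1)$. Put
\[
\mathcal N_\br=\{x\in\g_{V_0}:\rank x^i\le\dim V_i\ \ (1\le i\le d),\
x^{d+1}=0\}.
\]
A simple $V_0$-module has \emph{type $\br$} if it has infinitesimal character
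$\lambda_\br$ and associated variety contained in $\mathcal N_\br$. Write
$\br'=(r_2,\dots,r_d)$.

\begin{lem}\label{unip}
\begin{enumerate}
\item[(a)] If a $V_1$-module $\pi$ has type $\br'$, then the composition factors
of the $V_0$-modules $\Theta_j(\pi)$ have type $\br$.
\item[(b)] Modules of type $\br$ are weakly unipotent. They are unitary if $V_0$
is orthogonal.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from Lemma \ref{AV} and the identity
$(\phi\phi^*)^{i+1}=\phi(\phi^*\phi)^i\phi^*$.

For (b), suppose first that $V_0$ is not metaplectic. Put
$N_i=\sum_{j>i}(2r_j+1)$. The Barbasch--Vogan dual of the partition $(2r_i+1)$
is the largest orbit on which $x^{d+1}=0$ and $\rank x^i\le N_i$ for
$1\le i\le d$. In the odd orthogonal case the bound is $N_i+1$. Since
$\rank x^i$ is even when $(-1)^i=-\epsilon_{V_0}$, the closure of this orbit is
$\mathcal N_\br$. So modules of type $\br$ are special unipotent, and are
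unitary by \cite{BMSZ}.

By \cite[Section 5]{BV}, a primitive ideal with integral infinitesimal character
$\mu$ and associated variety in $\mathcal N_\br$ satisfies
$|\mu|\ge|\lambda_\br|$. Tensoring with a finite-dimensional module does not
enlarge associated varieties, so weak unipotence follows.

Now let $V_0$ be metaplectic. Let $\sigma$ be a simple module with infinitesimal
character $\mu$, whose coordinates lie in $\I$, and with associated variety in
$\mathcal N_\br$. Lift $\sigma$ to an orthogonal space in the stable range, with
$r\ge r_1$. By (T3) and Lemma \ref{AV}, the inequality above applies to the lift
and to $(r,r_1,\dots,r_d)$. The string $(r,r-1,\dots)$ occurs on both sides.
Cancelling it gives $|\mu|\ge|\lambda_\br|$, and we conclude as before.
\end{proof}

A \emph{Howe family} of type $\br$ is a set $\cF$ of isomorphism classes of
pairs $(V_0,\pi)$, with $\pi$ a simple $V_0$-module. The type and dimension of
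$V_0$ are fixed, but its signature may vary. The definition is recursive. For
$d=0$ the family consists of all such pairs. For $d>0$ it is built from a Howe
family $\cF'$ of type $\br'$ in one of two ways.
\begin{itemize}
\item If $V_0$ is symplectic, fix $c\in\Z/4\Z$. Take the lifts $\theta(\tau)$
with $(V_1,\tau)\in\cF'$ and $\sig V_1\equiv c$.
\item If $V_0$ is orthogonal, fix $e\in\{0,1\}$. Take the modules
$\theta(\tau)\otimes\varsigma^e\det^j$ with $\tau\in\cF'$, $j\in\{0,1\}$ and
$V_0$ of any signature.
\end{itemize}
By Lemma \ref{unip} the members of $\cF$ have type $\br$. An orthogonal family
$\cF$ is stable under $\det$, and $\cF\otimes\varsigma$ is again a Howe family.
Taking contragredients or changing the additive character only permutes the Howe
families, so our normalization of $\Theta$ is immaterial here.

For an ordered sequence $\bD$ and a space $V$ of the appropriate dimension,
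define
\[
I(V,\bD,\cF)=\bigoplus_\bp\ \bigoplus_{(V',\pi)\in\cF}\cR_\bp(\pi).
\]
In the inner sum $V'$ is the space determined by $V$ and $\bp$. If $V$ is
orthogonal, then
\begin{equation}\label{sigs}
\sig V\equiv\sig V'+2\textstyle\sum_i a_i\pmod4 .
\end{equation}
In that case $I(V,\bD,\cF)$ is unitary by Lemmas \ref{fair} and \ref{unip}, and
is isomorphic to its twist by $\det$.

\begin{thm}\label{mfree}
The module $I(V,\bD,\cF)$ is multiplicity free for every ordered sequence $\bD$
and every Howe family $\cF$.
\end{thm}

\subsection{The packets of M\oe glin and Renard}

Let $V$ be the space of $G(\R)$. Take $\I=\frac12+\Z$ if $V$ is odd orthogonal,
and $\I=\Z$ otherwise. View $\psi_G$ as a self-dual representation of
$W_\R\times\mathrm{SL}_2$, and let $\nu_a$ be the irreducible representation of
$\mathrm{SL}_2$ of dimension $a$.

An irreducible summand of $\psi_G$ has \emph{good parity} if the coordinates of
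its infinitesimal character lie in $\I$. Such summands are of two kinds. The
\emph{unipotent} ones are $\eta\boxtimes\nu_{2r+1}$ with
$\eta\in\{1,\mathrm{sgn}\}$. The others are $\mu_t\boxtimes\nu_a$, where $t>0$
and $\mu_t$ is two-dimensional with infinitesimal character $\pm t/2$. To the
latter we attach the segment $[\frac{t-a+1}2,\frac{t+a-1}2]$. Put
\[
\pi(\psi_G,V)=\bigoplus_{\tilde\pi}\dim\bigl(\tau^\Ar_{\psi_G}(\tilde\pi)\bigr)\,\pi .
\]
For orthogonal $V\neq0$, each $\pi$ here is to be induced to the full orthogonal
group. The result then depends only on $\tilde\pi$.

\begin{thm}[M\oe glin, M\oe glin--Renard]\label{MR}
\mbox{}
\begin{enumerate}
\item[(a)] {\rm\cite{M2,MR3}} Let
$\psi_u=\boxplus_i\,\eta_i\boxtimes\nu_{2r_i+1}$ be unipotent of good parity.
Its packets on all pure real forms are multiplicity free. Their members arise by
successive theta lifts, which add the summands in increasing order of dimension.
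The characters $\eta_i$ prescribe the discriminants of the orthogonal spaces one
lifts from, and the spinor norm twists on those one lifts to.
\item[(b)] {\rm\cite{MR1,MR2}} Let $\psi_G$ have good parity, with unipotent
part $\psi_u$ and ordered sequence of segments $\bD$. Then
\[
\pi(\psi_G,V)\cong\bigoplus_\bp\cR_\bp\bigl(\pi(\psi_u',V')\bigr),
\]
where $\psi_u'$ is $\psi_u$ or $\psi_u\otimes\mathrm{sgn}$, independently of
$\bp$.
\item[(c)] {\rm\cite{MR1,MR4}} In general write
$\psi_G=\psi_1\boxplus\psi_0\boxplus\psi_1^*$, where $\psi_0$ is the part of
good parity. Let $\pi_{\psi_1}$ be the representation of a general linear group
attached to $\psi_1$. The packet of $\psi_G$, with its multiplicities, is
obtained from that of $\psi_0$ by the parabolic induction
$\pi\mapsto\pi_{\psi_1}\rtimes\pi$. Each of these induced representations is
irreducible.
\end{enumerate}
\end{thm}

A general form of (b) for microlocal packets is proved in \cite{AIMV}.

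We use (a) in the following form. There is a Howe family $\cF$ such that, for
all $V'$ in one class of pure real forms, $\pi(\psi_u,V')$ is a direct sum of
distinct members of $\cF$. For orthogonal groups, note that a member $\sigma$ of
$\cF$ satisfies $\sigma\not\cong\sigma\otimes\det$ when $V'\ne0$, by (T2)(b). Its
restriction to the special orthogonal group is therefore irreducible and induces
to $\sigma\oplus(\sigma\otimes\det)$.

\section{Cohomological induction for symplectic groups}\label{sympsec}

This section contains three applications of localization. They all rest on the
following standard principle \cite{BB,V2}. Let $\cD$ be a sheaf of twisted
enveloping algebras on a partial flag variety $X$. Suppose that $H^0(X,\cdot)$
is exact on $\cD$-modules, and that $\cU(\g)$ maps onto $H^0(X,\cD)$ with kernel
$J$.

\begin{description}
\item[(L)] The functor $H^0$ gives a bijection from the simple equivariant
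$\cD$-modules with nonzero sections to the simple $(\g,K)$-modules killed by
$J$. If $H^0$ kills no nonzero module, it is an equivalence of categories, with
inverse $N\mapsto\cD\otimes_{\cU(\g)}N$.
\end{description}

\subsection{The largest segment}

Let $V$ be symplectic, write $\g=\g_V$, and let $\Delta=[B,A]$. Let $\lambda'$
be an infinitesimal character for $V'$. Define $\cD$ to be the quotient of
$\cO_{X_V}\otimes\cU(\g)$ in which, at each point $W$, the nilradical $\fu$ acts
by zero, $\gl(W)$ acts by $\chi_\Delta$, and the centre of $\cU(\g_{V'})$ acts
by $\lambda'$. Every $\cD$-module has infinitesimal character
$(\Delta,\lambda')$.

\begin{lem}\label{loc}
Suppose that $|B|\le A$ and that $\lambda'$ is bounded by $A$.
\begin{enumerate}
\item[(a)] $\cD$-modules have no higher cohomology.
\item[(b)] $\cU(\g)\to H^0(X_V,\cD)$ is surjective.
\item[(c)] If $a=1$, $A\ge1$ and $\lambda'$ is bounded by $A-1$, then every
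nonzero $\cD$-module has nonzero sections.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cL$ be the ample line bundle $\det W^*$, and put $F_n=H^0(X_V,\cL^n)$.

(a) For a $\cD$-module $\cM$ consider the inclusion
\begin{equation}\label{BBsplit}
\cM\to\cM\otimes\cL^n\otimes F_n^* .
\end{equation}
Its cokernel is filtered by sheaves $\cM\otimes\mathcal E$, with $\mathcal E$ an
irreducible homogeneous bundle. The highest weight of $\mathcal E$ for $\GL(W)$
is $(-k_a,\dots,-k_1)$, where $k_1\ge\cdots\ge k_a\ge0$ and $k_1>0$. Every
generalized infinitesimal character of $\cM\otimes\mathcal E$ therefore has a
coordinate $A+k_1$. That of $\cM$ is bounded by $A$. Hence \eqref{BBsplit}
splits as a map of sheaves of $\g$-modules, and is injective on cohomology.

A class in $H^i(\cM)$ comes from a coherent $\cO$-submodule. If $i>0$, Serre
vanishing shows that \eqref{BBsplit} kills this class for large $n$. The class
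is therefore zero.

(b) By Kostant's theorem, $\mathrm{gr}\,\cD$ is the direct image of the
structure sheaf of the irreducible variety
\[
\mathcal Z=\{(W,x)\in X_V\times\g:\ x\text{ is nilpotent and }xW=0\}.
\]
Put $2n'=\dim V'$, and let $O$ be the nilpotent orbit of Jordan type
$(2n'+2,2^{a-1})$. Both $\mathcal Z$ and $O$ have dimension $\dim\g-a^2-n'$. The
kernel of any $x\in O$ is isotropic of dimension $a$, so $x$ has exactly one
preimage in $\mathcal Z$. Thus $\mathcal Z\to\overline O$ is proper and
birational.

By \cite[Theorem 16.2]{KP2}, a symplectic orbit closure is normal unless it has
a minimal degeneration of type $e$. Such a degeneration requires a Jordan block
of odd size, and $O$ has none. Hence $S(\g)$ maps onto
$\C[\overline O]=H^0(X_V,\mathrm{gr}\,\cD)$. Since
$\mathrm{gr}\,H^0(\cD)\subset H^0(\mathrm{gr}\,\cD)$, part (b) follows.

(c) Consider the surjection $\cM\otimes F_n\to\cM\otimes\cL^n$. The
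infinitesimal character of the target has a coordinate $A+n$, while those of the
kernel are bounded by $A+n-1$. So the surjection splits, and
$H^0(\cM\otimes\cL^n)$ embeds in $H^0(\cM)\otimes F_n$. If $\cM\ne0$, the former
is nonzero for large $n$.
\end{proof}

\begin{prop}\label{sympirr}
Let $V$ be symplectic, $|B|\le A$, and $\lambda'$ bounded by $A$. Let $\pi'$ run
over the simple $V'$-modules with infinitesimal character $\lambda'$, and
$(p,q)$ over the types with $p+q=a$. Then $\cR^i_{p,q}(\Delta,\pi')=0$ for
$i>0$. The nonzero modules $\cR^0_{p,q}(\Delta,\pi')$ are simple and pairwise
non-isomorphic.
\end{prop}

\begin{proof}
By (K), the sheaves $\cM_{p,q}(\Delta,\pi')$ are pairwise non-isomorphic simple
equivariant $\cD$-modules. Apply Lemma \ref{loc} and (L).
\end{proof}

\subsection{Nested segments}

On the Grothendieck groups of modules for symplectic spaces, define
\[
R_\Delta=\sum_{p+q=a}\ \sum_i(-1)^i\,\cR^i_{p,q}(\Delta,\cdot).
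\]

\begin{lem}\label{exchange}
If one of $\Delta_1,\Delta_2$ contains the other, then
$R_{\Delta_1}R_{\Delta_2}=R_{\Delta_2}R_{\Delta_1}$.
\end{lem}

\begin{proof}
Both sides may be computed in stages through the stabilizers of isotropic planes
$W=W^+\oplus W^-$ of dimension $a_1+a_2$. Fix such a $W$, and let $X$ be the
Grassmannian of $a_1$-planes $W_1\subset W$. Let $\cL$ be the homogeneous line
bundle whose infinitesimal character is $-\Delta_1$ on $W_1$ and $-\Delta_2$ on
$W/W_1$. Here we allow a common shift, which is the same for both orders.

The $K_W$-orbits $\Orb_{i,j}$ on $X$ are indexed by $i=\dim(W_1\cap W^+)$ and
$j=\dim(W_1\cap W^-)$. They are closed exactly when $i+j=a_1$. Their stabilizers
are unit groups of algebras, hence connected. So each orbit carries one simple
equivariant $D$-module $\mathcal I_{i,j}$. We must show that the virtual
$(\gl(W),K_W)$-module
\begin{equation}\label{closedsum}
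\sum_{i+j=a_1}\ \sum_k(-1)^kH^k(X,\cL\otimes\mathcal I_{i,j})
\end{equation}
is symmetric in $\Delta_1$ and $\Delta_2$.

The moment map of $T^*X$ is birational onto a normal variety \cite{KP1}. Thus
$\cU(\gl(W))$ maps onto the ring of global differential operators on $\cL$. The
kernel $J$ is the annihilator of a scalar generalized Verma module, and does not
depend on the order of the two segments \cite[15.27]{Ja}. We claim that
\eqref{closedsum} is the sum of all simple $(\gl(W),K_W)$-modules killed by $J$,
each taken once. The claim implies the lemma. Passing from $W$ to $W^*$ replaces
$(\Delta_1,\Delta_2)$ by $(-\Delta_2,-\Delta_1)$, so in proving the claim we may
assume $\Delta_1\subset\Delta_2$.

The proof of Lemma \ref{loc}(a) shows that higher cohomology vanishes. This time
every infinitesimal character in the cokernel of \eqref{BBsplit} has a
coordinate greater than $-B_2$, and $-B_2$ is the largest coordinate of
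$-(\Delta_1\cup\Delta_2)$. By (L), it remains to show that
$H^0(X,\cL\otimes\mathcal I_{i,j})=0$ when $i+j<a_1$.

Let $\mathrm{Fl}$ be the variety of flags $W_0\subset W_1$ with $\dim W_0=i+j$.
Let $f$ and $g$ be its projections to $W_1$ and $W_0$. The planes $W_0$ of type
$(i,j)$ form a closed orbit. Let $\mathcal J$ be the $D$-module of this orbit.
The map $f$ is birational from the support of $g^*\mathcal J$ onto
$\overline{\Orb}_{i,j}$, so $\mathcal I_{i,j}$ is a subquotient of a cohomology
sheaf of $f_+g^*\mathcal J$. Since $H^0$ is exact, it suffices to show that
$\cL\otimes f_+g^*\mathcal J$ has no hypercohomology. Compute $f_+$ by the
relative de Rham complex $\Omega_f^\bullet$. By the projection formula, it is
then enough to show
\[
Rg_*(f^*\cL\otimes\Omega^k_f)=0\quad\text{for all }k.
\]
By Kostant's theorem, the irreducible summands of $f^*\cL\otimes\Omega^k_f$ have
the infinitesimal characters obtained by distributing $-\Delta_1$ between $W_0$
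and $W_1/W_0$, and keeping $-\Delta_2$ on $W/W_1$. As $W_1/W_0\ne0$ and
$\Delta_1\subset\Delta_2$, these are singular for $\GL(W/W_0)$. Bott's theorem
gives the vanishing.
\end{proof}

\subsection{Irreducibility of the full theta lift}

\begin{prop}\label{bigtheta}
Let $V$ be orthogonal. Let $\pi$ be a simple unitary $V$-module whose
infinitesimal character $\lambda$ is bounded by $r=r(V,U)$. Then $\Theta(\pi)$
is simple or zero.
\end{prop}

\begin{proof}
For large $r$ this is (T3). We use descending induction on $r$. Let
$U_1=U_0\oplus U$, with $U_0$ a symplectic plane, and let $N$ be the full theta
lift of $\pi$ to $U_1$. By induction $N$ is simple or zero.

Apply Lemma \ref{loc} to $U_1$, with $\Delta=\{r+1\}$ and
$\lambda'=(\lambda,r,r-1,\dots)$. By part (c) and (L), the sheaf
$\cD\otimes_{\cU(\g_{U_1})}N$ on $\mathbb P(U_1)$ is simple or zero. So is its
restriction to the open $K_{U_1}$-orbit. That orbit contains a line
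$x\subset U_0$ different from $U_0^\pm$. The stabilizer of $x$ in $K_{U_1}$ is
generated by $K_U$ and a finite subgroup that is central in the stabilizer and
acts trivially on $\g_U$. By (K), the fibre $F$ at $x$ is a simple $U$-module or
zero. Explicitly, $F$ is the largest quotient of $N/\fu_xN$ on which $\gl(x)$
acts by $\chi_\Delta$ and the centre of $\cU(\g_U)$ acts by $\lambda'$.

Write $\omega_{V,U_1}=\omega_{V,U_0}\otimes\omega_{V,U}$. The first factor is
free of rank one over $S(V\otimes x)$, generated by the vacuum. Reduction modulo
$V\otimes x$ therefore gives a surjection $\omega_{V,U_1}\to\omega_{V,U}$,
equivariant for $(\g_V,K_V)$ and $(\g_U,K_U)$.

The algebra $\fu_x$ acts by elements of $(V\otimes x)(V\otimes x^\perp)$, so
this surjection kills $\fu_x\omega_{V,U_1}$. On the quotient $\gl(x)$ acts by
$\det^{\dim V/2}$. This is $\chi_\Delta$, because
$\rho_{U_1}=\frac12\dim V+r+1$. Hence $\Theta(\pi)$ is a quotient of $F$.
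\end{proof}

\section{The commutation of theta lifting with cohomological induction}
\label{commsec}

In this section we compute the theta lift of a cohomologically induced module.
If $\kappa$ is a character of the orthogonal member of a pair $(V,U)$, we write
$\Theta_j^\kappa$ for the functor defined by $\omega_{V,U}\otimes\kappa$.

\begin{prop}\label{commute}
Let $r=r(V,U)$, and let $\Delta=[B,A]$ satisfy $B\ge-r$. Let $V'$ and $U'$ be
the spaces obtained from $V$ and $U$ using planes of type $(p,q)$, where
$p+q=a$. Put $\kappa=\varsigma^a\det^p$. Let $\pi'$ be a $V'$-module such that
\[
\cR^i_{p,q}(\Delta,\pi')=0\quad\text{and}\quad
\cR^i_{p,q}(\Delta,\Theta^\kappa_j(\pi'))=0\qquad(i>0,\ j\ge0).
\]
Then for all $j$
\[
\Theta_j\bigl(\cR^0_{p,q}(\Delta,\pi')\bigr)\cong
\cR^0_{p,q}\bigl(\Delta,\Theta^\kappa_j(\pi')\bigr).
\]
If $U$ has no isotropic plane of type $(p,q)$, the right side is understood to
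be zero.
\end{prop}

\begin{proof}
Keep the notation $W,\fq,\fu,S,Z$ of Section \ref{cohind} for $V$. Write
$\h=\g_U$, $\omega=\omega_{V,U}$, $u=\dim U$ and $u^\pm=\dim U^\pm$.

\medskip\noindent\emph{Step 1: reduction to $\fq$-homology.}
Let
\[
C_n=\Bigl(\textstyle\bigwedge^n(\fq/\fk_L)\otimes\omega\otimes Z\Bigr)_{K_L}
\]
be the complex computing $H_n(\fq,K_L;\omega\otimes Z)$. Shapiro's lemma gives a
spectral sequence
\[
H_i\bigl(\g_V,K_V;\omega\otimes P_k(\cU(\g_V)\otimes_\fq Z)\bigr)
\Longrightarrow H_{i+k}(C).
\]
By \eqref{bernstein} and the first hypothesis, only $k=S$ contributes. Thus
\begin{equation}\label{step1}
\Theta_j\bigl(\cR^0_{p,q}(\Delta,\pi')\bigr)\cong H_{S+j}(C).
\end{equation}

\medskip\noindent\emph{Step 2: the Fock model as a sheaf.}
Put
\[
Y=\Hom(W,U),\qquad Y_0=\Hom(W^+,U^+)\oplus\Hom(W^-,U^-).
\]
The Weyl algebra of $(W\oplus W^*)\otimes U$ is the ring of differential
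operators on $Y$. Accordingly $\omega=\delta\otimes\omega_{V',U}$, where
$\delta$ is the $D$-module of distributions supported on $Y_0$. The algebra $\h$
acts on $\delta$ by vector fields, and $\gl(W)$ acts by vector fields plus
$\frac u2\mathrm{tr}$.

The nilradical $\fu$ has a central subalgebra $\fz$, equal to $\bigwedge^2W$ or
$S^2W$, with $\fu/\fz=W\otimes V'$. At a point $\phi\in Y$, up to nonzero
constants, $w_1w_2\in\fz$ acts by the scalar $(\phi w_1,\phi w_2)$. The element
$w_1\otimes v'$ acts on $\omega_{V',U}$ by $v'\otimes\phi(w_1)$.

Let $Y^\circ\subset Y$ be the set of injective maps, and let $\mathrm{Gr}$ be
the Grassmannian of $a$-planes in $U$. Taking images defines a $\GL(W)$-torsor
$\varpi:Y^\circ\to\mathrm{Gr}$. In the definition of $C$, replace $\omega$ by
$\varpi_*(\omega|_{Y^\circ})$. This gives a complex $\mathcal C$ of
quasi-coherent sheaves on $\mathrm{Gr}$, with $\cO$-linear differential and
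compatible actions of $\h$ and $K_U$.

\medskip\noindent\emph{Step 3: non-injective maps do not contribute.}
We claim that
\begin{equation}\label{step3}
C_n=H^0(\mathrm{Gr},\mathcal C_n),\qquad H^i(\mathrm{Gr},\mathcal C_n)=0
\quad(i>0).
\end{equation}
Filter $\delta$ by the order of normal derivatives. The graded pieces are
$\C[Y_0]\otimes S^k(Y/Y_0)$, tensored with the vacuum line. Taking
$K_{V'}$-coinvariants is exact and may be postponed. Then the graded pieces of
$C_n$ are direct sums of spaces $(\C[Y_0]\otimes\varrho)^{K_W}$, with $\varrho$
an irreducible representation of $K_W$. Those of $\mathcal C_n$ are the
corresponding sums of homogeneous bundles on
$\mathrm{Gr}(p,U^+)\times\mathrm{Gr}(q,U^-)$.

Suppose that every weight of $\varrho$ has its $W^+$-coordinates at most $u^+-p$
and its $W^-$-coordinates at most $u^--q$. Then the Cauchy formula and Bott's
theorem show that the bundle has no higher cohomology, and that its space of
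sections is $(\C[Y_0]\otimes\varrho)^{K_W}$. This includes the cases $p>u^+$ and
$q>u^-$, where both are zero.

We check the condition for a $W^+$-coordinate. The factor $\bigwedge\fu$
contributes at most $2\rho_V$, and $\bigwedge(\gl(W)/\fk_W)$ at most $q$. The
vacuum contributes $\frac u2-u^-$, the factor $S^k(Y/Y_0)$ at most $0$, and $Z$
contributes $-\frac t2-\rho_V$. By \eqref{rdef} the total is at most
\[
\rho_V+q+\tfrac u2-u^--\tfrac t2=(u^+-p)-(r+B)\le u^+-p .
\]
The computation for $W^-$ is the same. Cohomology commutes with direct limits,
so \eqref{step3} follows.

\medskip\noindent\emph{Step 4: the homology sheaves of $\mathcal C$.}
Let $\widetilde X=\varpi^{-1}(X_U)$ be the variety of injective maps with
isotropic image. The functions in $\fz$ cut out $\widetilde X$ transversally in
$Y^\circ$. If $U$ has no isotropic plane of type $(p,q)$, then
$\widetilde X\cap Y_0$ is empty. In that case $\mathcal C$ is acyclic, and the
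proposition follows from \eqref{step1} and \eqref{step3}.

Otherwise $\widetilde X\cap Y_0$ is a single $K_U\times K_W$-orbit. Fix $\phi$
in it and put $E=\phi(W)$. The stabilizer of $\phi$ in
$\h\oplus\gl(W)\oplus\g_{V'}$ is $\fq_E\oplus\g_{V'}$. Here $\fq_E\subset\h$ is
the stabilizer of $E$, and $\gl(E)\cong\gl(W)$ is embedded diagonally.

We apply the Hochschild--Serre spectral sequence along
$\fz\subset\fu\subset\fu+\gl(W)\subset\fq$. Each stage produces equivariant
sheaves supported on one closed orbit. By (K) they may be computed on fibres.

(i) The $\fz$-homology is the derived restriction to $\widetilde X$. The
functions in $\fz\cap\fk_V$ vanish on $Y_0$, and those in $\fz\cap\fp_V$ cut out
$\widetilde X\cap Y_0$ transversally in $Y_0\cap Y^\circ$. Now compare derived
fibres at $\phi$ on $Y$ and on $\widetilde X$. We find that the homology is
concentrated in degree $\dim(\fz\cap\fk_V)$, with fibre
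$\ell_1\otimes\omega_{V',U}\otimes Z$. Here $\ell_1$ is the one-dimensional
fibre of $\delta$.

(ii) On this fibre $\fu/\fz$ acts as $V'\otimes E$. Write
$\omega_{V',U}=\omega_{V',E\oplus E^*}\otimes\omega_{V',U'}$. The first factor
is the module of distributions on $\Hom(E,V')$ supported on a linear subspace.
The codimension of that subspace is
\[
\dim\bigl((V'\otimes E)\cap\mathbb L\bigr)=S-\dim(\fz\cap\fk_V).
\]
Its $V'\otimes E$-homology is a line $\ell_2$, placed in this degree. So the
$\fu$-homology is concentrated in degree $S$, with fibre
\begin{equation}\label{fibre}
\ell_1\otimes\ell_2\otimes\omega_{V',U'}\otimes Z .
\end{equation}
The nilradical of $\fq_E$ acts on $\omega_{V',U}$ by elements of
$(V'\otimes E)(V'\otimes E^\perp)$. It therefore acts on \eqref{fibre} by zero.

(iii) Along $\varpi^{-1}(E)\cong\GL(W)$, the resulting sheaf is the module of
distributions supported on $K_W$, tensored with \eqref{fibre}. That module is
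$\cU(\gl(W))\otimes_{\fk_W}\C[K_W]$. It is a projective $(\gl(W),K_W)$-module
with one-dimensional coinvariants, on which right translation acts trivially.
Hence the $(\gl(W),K_W)$-homology is concentrated in degree zero. It is a sheaf
on $X_U$ whose fibre at $E$ is again \eqref{fibre}.

(iv) We identify the characters in \eqref{fibre}. The algebras $\g_{V'}$ and
$\g_{U'}$ have no nonzero characters invariant under $K_{V'}$ and $K_{U'}$, so
they act trivially on $\ell_1\otimes\ell_2$. The character of $\gl(E)$ is
determined by its centre, which preserves the supports of both modules of
distributions. Only the shifts $\frac u2\mathrm{tr}$ and
$\frac12\dim V'\,\mathrm{tr}$ therefore contribute on $\ell_1$ and $\ell_2$. So
$\gl(E)$ acts on \eqref{fibre} by the power
\[
\tfrac u2+\tfrac12\dim V'-\tfrac t2-\rho_V=\rho_U-\tfrac t2
\]
of the determinant. This is the character $\chi_\Delta$ for $U$.

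The orthogonal one of $K_{V'}$, $K_{U'}$ fixes the vacuum vectors. It therefore
acts on $\ell_1\otimes\ell_2$ by the determinants of the conormal spaces. If $U$
is orthogonal, this character is $\det_{U'^+}^q\det_{U'^-}^p=\kappa$. If $V$ is
orthogonal, it is $\det_{V'^+}^p\det_{V'^-}^q$. Multiplying by the character
$\det^a$ of $\bigwedge^{\rm top}\fu^*$ in $Z$ gives $\kappa$ again. Thus
\eqref{fibre} equals
$\chi_\Delta\otimes\omega_{V',U'}\otimes\kappa\otimes\pi'$.

Finally take $(\g_{V'},K_{V'})$-homology, which commutes with the exact fibre
functor. We obtain
\[
\mathcal H_{S+j}(\mathcal C)\cong\cM_{p,q}\bigl(\Delta,\Theta^\kappa_j(\pi')\bigr).
\]

\medskip\noindent\emph{Step 5: conclusion.}
By \eqref{step3}, the homology of $C$ is the hypercohomology of $\mathcal C$. By
Step 4 and the second hypothesis, the homology sheaves of $\mathcal C$ have no
higher cohomology. Hence
$H_{S+j}(C)\cong\cR^0_{p,q}(\Delta,\Theta^\kappa_j(\pi'))$. Together with
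\eqref{step1}, this proves the proposition.
\end{proof}

\begin{cor}\label{commute2}
Let $\bD$ be ordered, let $\pi$ have type $\br'=(r_2,\dots,r_d)$, and suppose
that $r(V,U)$ is at least every $r_i$ and every $A_i$. Put $a=\sum a_i$,
$p=\sum p_i$ and $\kappa=\varsigma^a\det^p$. Then
\[
\Theta_j\bigl(\cR_\bp(\pi)\bigr)\cong\cR_\bp\bigl(\Theta_j^\kappa(\pi)\bigr)
\quad\text{for all }j.
\]
\end{cor}

\begin{proof}
We have $B_i>-A_i\ge-r(V,U)$, and removing isotropic planes of the same
dimension from $V$ and $U$ does not change $r(V,U)$. By Lemma \ref{unip}, the
composition factors of $\pi$ and of all twists of $\Theta_j(\pi)$ are weakly
unipotent. Now use induction on $m$. At each stage Lemma \ref{fair} supplies the
hypotheses of Proposition \ref{commute}, and the twists commute with the
functors $\cR^i$.
\end{proof}

For example, for the compact group $\mathrm O(6)$ one has
$\cR^0_{3,0}([0,2],1)=1\oplus\det$. By Corollary \ref{commute2} and (T3), the
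module $\cR^0_{3,0}([0,2],1)$ of $\Sp_{2n}(\R)$ is
$\theta(1)\oplus\theta(\det)$ for $n\ge6$. So Proposition \ref{sympirr} fails
for orthogonal groups. It also fails for symplectic groups without the bound on
$\lambda'$.

\section{The proof of Theorem \ref{mfree}}\label{proofsec}

Throughout this section $\bD$ has $m\ge1$ segments and $\cF$ has type
$\br=(r_1,\dots,r_d)$. Put $A=\max A_i$ and $a=\sum a_i$. The first lemma
removes or adds a unipotent summand, and the second removes a segment.

\begin{lem}\label{row}
Suppose that $d\ge1$ and $r_1\ge A$. Let $\cF$ be built from $\cF'$, and let $V$
denote spaces with $r(V,U)=r_1$.
\begin{enumerate}
\item[(a)] Let $U$ be symplectic, with $\cF$ defined by the class $c$. Then
$I(U,\bD,\cF)$ is multiplicity free if and only if
$I(V,\bD,\cF'\otimes\varsigma^a)$ is multiplicity free for every $V$ with
$\sig V\equiv c+2a\pmod4$.
\item[(b)] Let $U$ be orthogonal. If $I(V,\bD,\cF')$ is multiplicity free, then
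so is $I(U,\bD,\cF)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The members $\tau$ of $\cF'$ are unitary, with infinitesimal character
bounded by $r_1$. Let $\tau$ run over those in the class $c$. By Proposition
\ref{bigtheta}, (T1) and (T2)(c), the nonzero modules $\Theta(\tau)$ are exactly
the members of $\cF$, each listed once. The family $\cF'$ is stable under
$\det$, so Corollary \ref{commute2} and \eqref{sigs} give
\[
I(U,\bD,\cF)\cong\bigoplus_{\sig V\equiv c+2a}
\Theta\bigl(I(V,\bD,\cF'\otimes\varsigma^a)\bigr).
\]
Each $I(V,\bD,\cF'\otimes\varsigma^a)$ is a direct sum of simple unitary modules
$\sigma$, again with infinitesimal character bounded by $r_1$. By the same three
results, the nonzero $\Theta(\sigma)$ are simple, and distinct pairs
$(V,\sigma)$ have distinct lifts. So the left side is multiplicity free if and
only if every $\sigma$ with $\Theta(\sigma)\ne0$ occurs at most once.

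The modules $\sigma$ and $\sigma\otimes\det$ occur with the same multiplicity,
and by (T2)(a) one of them has a nonzero lift. This proves (a).

(b) Let $\cF$ be defined by $e$, and put $I'=I(V,\bD,\cF')$. The functor
$\cR_\bp$ is exact on the modules concerned, by Lemmas \ref{fair} and
\ref{unip}. So Corollary \ref{commute2} shows that
$\cR_\bp(\theta(\tau)\otimes\varsigma^e\det^j)$ is a quotient of
$\Theta(\cR_\bp(\tau))\otimes\varsigma^{e+a}\det^{j+p}$. Summing over $\bp$,
$\tau$ and $j$, we see that $I(U,\bD,\cF)\otimes\varsigma^{e+a}$ is a quotient
of
\[
M=\Theta(I')\oplus\bigl(\Theta(I')\otimes\det\bigr).
\]
This quotient is unitary, hence semisimple. It therefore suffices to show that
$\dim\Hom(M,\sigma)\le1$ for every simple $\sigma$.

Since $\Theta$ is right exact, $\dim\Hom(\Theta(I'),\sigma)$ is at most the
number of composition factors of $I'$ whose theta lift is $\sigma$. By (T1) and
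the hypothesis, this number is at most one. By (T2)(b) it is zero for at least
one of $\sigma$ and $\sigma\otimes\det$.
\end{proof}

\begin{lem}\label{seg}
Suppose Theorem \ref{mfree} holds for sequences of $m-1$ segments. If $V$ is
symplectic and $r_i\le A$ for all $i$, then $I(V,\bD,\cF)$ is multiplicity free.
\end{lem}

\begin{proof}
Let $k$ be the least index with $A_k=A$. For $i<k$ we have $t_i\ge t_k$ and
$A_i<A_k$. Hence $B_i>B_k$, and $\Delta_i\subset\Delta_k$. Let $\bD'$ be the
ordered sequence obtained by deleting $\Delta_k$. By Lemmas \ref{fair} and
\ref{exchange}, in the Grothendieck group
\[
I(V,\bD,\cF)=R_{\Delta_1}\cdots R_{\Delta_m}\Bigl(\sum_{\pi\in\cF}\pi\Bigr)
=R_{\Delta_k}\bigl(I(V',\bD',\cF)\bigr).
\]
By hypothesis $I(V',\bD',\cF)$ is multiplicity free. Its infinitesimal character
is bounded by $A$, because $|B_i|\le A_i\le A$ and $r_i\le A$. Proposition
\ref{sympirr} completes the proof.
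\end{proof}

\begin{proof}[Proof of Theorem \ref{mfree}]
We use induction on $m$, and for fixed $m$ on $d$. If $m=0$, the module is a sum
of distinct members of $\cF$. Let $m\ge1$.

Suppose first that $r_i\le A$ for all $i$, which includes the case $d=0$. If $V$
is symplectic, Lemma \ref{seg} applies. If $V$ is orthogonal, let $U$ be the
symplectic space with $r(V,U)=A$. Let $\cF^+$ be the Howe family of type
$(A,r_1,\dots,r_d)$ built from $\cF\otimes\varsigma^a$ and the class
$c=\sig V-2a$. Lemma \ref{seg} shows that $I(U,\bD,\cF^+)$ is multiplicity free.
This uses only the induction hypothesis for $m-1$. By Lemma \ref{row}(a),
$I(V,\bD,\cF)$ is multiplicity free.

If instead $r_1>A$, Lemma \ref{row} reduces the assertion to the same sequence
$\bD$ and a family with $d-1$ entries.
\end{proof}

\section{The comparison of $\widetilde\Pi^\Ar_{\psi_G}$ and
$\Pi^\ABV_{\psi_G}$}\label{compsec}

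It remains to translate Theorem \ref{mfree} into statements about the two kinds
of packet.

\begin{proof}[Proof of Theorem \ref{main}]
(a) Suppose that $\psi_G$ has good parity. By \eqref{sigs}, the spaces $V'$ in
Theorem \ref{MR}(b) lie in one class of pure real forms. Parts (a) and (b) of
that theorem therefore exhibit $\pi(\psi_G,V)$ as a direct summand of some
$I(V,\bD,\cF)$. By Theorem \ref{mfree} it is multiplicity free. Hence every
$\tau^\Ar_{\psi_G}(\tilde\pi)$ is one-dimensional.

For general $\psi_G$ we use Theorem \ref{MR}(c). We only need to know that the
orbit of $\pi_{\psi_1}\rtimes\pi$ determines that of $\pi$. The infinitesimal
character of $\pi$ has all its coordinates in $\I$, and that of $\pi_{\psi_1}$
has none. Expand both in standard characters. Inducing a pair of these gives a
standard character whose Langlands data are the union of the two sets of data.
The data of the second factor are recovered, up to $w$, as the part with
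coordinates in $\I$. Thus $\pi_{\psi_1}\rtimes(\cdot)$ sends distinct orbits of
standard characters to nonzero virtual characters with disjoint expansions
modulo $w$. It is therefore injective on virtual characters modulo $w$, as
required.

(b) By (a) and \eqref{etaAr}, the coefficient of $\tilde\pi$ in
$\eta^\Ar_{\psi_G}$ is $\pm1$ if $\tilde\pi\in\widetilde\Pi^\Ar_{\psi_G}$, and
zero otherwise. Since $d(w\pi)=d(\pi)$, the terms of \eqref{etaABV} in one orbit
have the same sign. So \eqref{AAMthm} gives
\[
\sum_{\pi\in\tilde\pi}\dim\tau^\ABV_{\psi_G}(\pi)=
\begin{cases}
1,&\tilde\pi\in\widetilde\Pi^\Ar_{\psi_G},\\
0,&\text{otherwise,}
\end{cases}
\]
where $\tau^\ABV_{\psi_G}(\pi)=0$ for $\pi$ outside the packet. This is (b).

(c) The microlocal construction commutes with $w$, so
$\Pi^\ABV_{w\psi_G}=w\,\Pi^\ABV_{\psi_G}$. Thus $\pi$ lies in both packets
exactly when $\pi$ and $w\pi$ both lie in $\Pi^\ABV_{\psi_G}$. By (b), this
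happens exactly when $\pi\in\Pi^\ABV_{\psi_G}$ and $\pi=w\pi$.
\end{proof}

The irreducible ${}^\vee G$-equivariant perverse sheaves on the variety of
geometric parameters correspond to the irreducible representations of the pure
real forms of $G$. Part (b) therefore has a purely geometric form.

\begin{cor}
Let $G$ be a symplectic or special orthogonal group and $\psi_G$ an A-parameter.
The conormal bundle of $S_{\psi_G}$ occurs with multiplicity at most one in the
characteristic cycle of every irreducible ${}^\vee G$-equivariant perverse
sheaf.
\end{cor}

\begin{thebibliography}{AIMV}

\bibitem[AAM]{AAM} J.~Adams, N.~Arancibia Robert and P.~Mezo, \emph{Equivalent
definitions of Arthur packets for real classical groups}, Mem. Amer. Math. Soc.
300 (2024), no.~1503.

\bibitem[ABV]{ABV} J.~Adams, D.~Barbasch and D.~Vogan, \emph{The Langlands
classification and irreducible characters for real reductive groups}, Progr.
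Math. 104, Birkh\"auser, 1992.

\bibitem[AIMV]{AIMV} J.~Adams, A.~Ionov, L.~Mason-Brown and D.~Vogan, \emph{The
unitarity of Arthur packets for real reductive groups}, arXiv:2606.01609.

\bibitem[AM]{AM} N.~Arancibia Robert and P.~Mezo, \emph{Arthur packets for pure
real forms of symplectic and special orthogonal groups}, arXiv:2403.16748.

\bibitem[AMR]{AMR} N.~Arancibia, C.~M\oe glin and D.~Renard, \emph{Paquets
d'Arthur des groupes classiques et unitaires}, Ann. Fac. Sci. Toulouse Math. 27
(2018), 1023--1105.

\bibitem[Ar]{Ar} J.~Arthur, \emph{The endoscopic classification of
representations}, Amer. Math. Soc. Colloq. Publ. 61, 2013.

\bibitem[BB]{BB} A.~Beilinson and J.~Bernstein, \emph{Localisation de
$\g$-modules}, C. R. Acad. Sci. Paris 292 (1981), 15--18.

\bibitem[BMSZ]{BMSZ} D.~Barbasch, J.-J.~Ma, B.~Sun and C.-B.~Zhu, \emph{Special
unipotent representations of real classical groups: construction and
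unitarity}, arXiv:1712.05552.

\bibitem[BV]{BV} D.~Barbasch and D.~Vogan, \emph{Unipotent representations of
complex semisimple groups}, Ann. of Math. 121 (1985), 41--110.

\bibitem[Co]{Co} M.~Cossutta, \emph{Theta lifting for some cohomologically
induced representations}, arXiv:0909.3360.

\bibitem[HMSW]{HMSW} H.~Hecht, D.~Mili\v ci\'c, W.~Schmid and J.~Wolf,
\emph{Localization and standard modules for real semisimple Lie groups I},
Invent. Math. 90 (1987), 297--332.

\bibitem[Ho]{Ho} R.~Howe, \emph{Transcending classical invariant theory}, J.
Amer. Math. Soc. 2 (1989), 535--552.

\bibitem[Ja]{Ja} J.~C.~Jantzen, \emph{Einh\"ullende Algebren halbeinfacher
Lie-Algebren}, Springer, 1983.

\bibitem[KP1]{KP1} H.~Kraft and C.~Procesi, \emph{Closures of conjugacy classes
of matrices are normal}, Invent. Math. 53 (1979), 227--247.

\bibitem[KP2]{KP2} H.~Kraft and C.~Procesi, \emph{On the geometry of conjugacy
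classes in classical groups}, Comment. Math. Helv. 57 (1982), 539--602.

\bibitem[Ku]{Ku} S.~Kudla, \emph{On the local theta-correspondence}, Invent.
Math. 83 (1986), 229--255.

\bibitem[KV]{KV} A.~Knapp and D.~Vogan, \emph{Cohomological induction and
unitary representations}, Princeton University Press, 1995.

\bibitem[Li]{Li} J.-S.~Li, \emph{Theta lifting for unitary representations with
non-zero cohomology}, Duke Math. J. 61 (1990), 913--937.

\bibitem[LM]{LM} H.~Y.~Loke and J.-J.~Ma, \emph{Invariants and $K$-spectrums of
local theta lifts}, Compos. Math. 151 (2015), 179--206.

\bibitem[M1]{M1} C.~M\oe glin, \emph{Multiplicit\'e 1 dans les paquets d'Arthur
aux places $p$-adiques}, in On certain $L$-functions, Clay Math. Proc. 13, 2011,
333--374.

\bibitem[M2]{M2} C.~M\oe glin, \emph{Paquets d'Arthur sp\'eciaux unipotents aux
places archim\'ediennes et correspondance de Howe}, in Representation theory,
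number theory, and invariant theory, Progr. Math. 323, 2017, 469--502.

\bibitem[MR1]{MR1} C.~M\oe glin and D.~Renard, \emph{Sur les paquets d'Arthur
des groupes classiques r\'eels}, J. Eur. Math. Soc. 22 (2020), 1827--1892.

\bibitem[MR2]{MR2} C.~M\oe glin and D.~Renard, \emph{Sur les paquets d'Arthur
aux places r\'eelles, translation}, in Geometric aspects of the trace formula,
Simons Symp., Springer, 2018.

\bibitem[MR3]{MR3} C.~M\oe glin and D.~Renard, \emph{Sur les paquets d'Arthur
des groupes classiques et unitaires non quasi-d\'eploy\'es}, Lecture Notes in
Math. 2221, Springer, 2018, 341--361.

\bibitem[MR4]{MR4} C.~M\oe glin and D.~Renard, \emph{Sur les paquets d'Arthur
des groupes unitaires et quelques cons\'equences pour les groupes classiques},
Pacific J. Math. 299 (2019), 53--88.

\bibitem[MR5]{MR5} C.~M\oe glin and D.~Renard, \emph{Paquets d'Arthur des
groupes classiques complexes}, Contemp. Math. 691, 2017.

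\bibitem[MR6]{MR6} C.~M\oe glin and D.~Renard, \emph{Sur les paquets d'Arthur de
$\Sp(2n,\R)$ contenant des modules unitaires de plus haut poids, scalaires},
Nagoya Math. J. 241 (2021), 44--124.

\bibitem[Os]{Os} Y.~Oshima, \emph{Localization of cohomological induction},
Publ. Res. Inst. Math. Sci. 49 (2013), 361--391.

\bibitem[PP]{PP} V.~Protsak and T.~Przebinda, \emph{On the occurrence of
admissible representations in the real Howe correspondence in stable range},
Manuscripta Math. 126 (2008), 135--141.

\bibitem[Pr]{Pr} T.~Przebinda, \emph{The duality correspondence of infinitesimal
characters}, Colloq. Math. 70 (1996), 93--102.

\bibitem[SZ]{SZ} B.~Sun and C.-B.~Zhu, \emph{Conservation relations for local
theta correspondence}, J. Amer. Math. Soc. 28 (2015), 939--983.

\bibitem[Tr]{Tr} P.~Trapa, \emph{Annihilators and associated varieties of
$A_\fq(\lambda)$ modules for $\mathrm U(p,q)$}, Compositio Math. 129 (2001),
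1--45.

\bibitem[V1]{V1} D.~Vogan, \emph{Unitarizability of certain series of
representations}, Ann. of Math. 120 (1984), 141--187.

\bibitem[V2]{V2} D.~Vogan, \emph{Irreducibility of discrete series
representations for semisimple symmetric spaces}, Adv. Stud. Pure Math. 14
(1988), 191--221.

\end{thebibliography}
\end{document}
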